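\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The sharp Weyl law with singular potentials]{A necessary and sufficient condition for the sharp Weyl law with singular potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the Schr\"odinger operators $H_V=-\Delta_g+V$ on a compact Riemannian manifold for which the Weyl formula holds with error $O(\la^{n-1})$. We assume only that the negative part of $V$ is form bounded with relative bound less than one. The positive part may be any measurable function, and Dirichlet conditions may be imposed on any closed set. The sharp Weyl law then holds if and only if the corresponding estimate holds for the heat trace, and this is equivalent to a simple variational condition. In particular, the Kato class and integrability assumptions in the theorem of Huang and Sogge are not needed, and the logarithm in Courant's error bound can be removed for Lipschitz domains in every dimension. We also characterize the potentials for which the Duistermaat--Guillemin theorem persists, and obtain the optimal error $O(\la^{n-2})$ on the standard torus when $n\ge5$ and $V\in L\log L$.
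\end{abstract}

\maketitle

\section{Introduction}

We study the error term in the Weyl formula for
\[
H_V=-\Delta_g+V(x)
\]
on a smooth, compact, connected Riemannian manifold $(M,g)$ without boundary, of dimension $n\ge2$. Let $|E|$ be the Riemannian volume of $E\subset M$, and let $c_n$ be $(2\pi)^{-n}$ times the volume of the Euclidean unit ball. If $N^0(\la)$ counts the eigenvalues of $-\Delta_g$ below $\la^2$, then by Avakumovi\'c \cite{Av}, Levitan \cite{Le} and H\"ormander \cite{Ho},
\begin{equation}\label{weyl}
N^0(\la)=c_n|M|\la^n+O(\la^{n-1}),
\end{equation}
and the error is optimal on the sphere. Huang and Sogge \cite{HS} extended \eqref{weyl} to $H_V$ when $V\in L^1(M)$ and $V^-=\max\{0,-V\}$ is in the Kato class. For $n=3$, Frank and Sabin \cite{FS} treated sums of Kato class and $L^{3/2}$ potentials. Huang, Wang and Zhang \cite{HWZ} carried the result of \cite{HS} over to manifolds with smooth boundary. Our aim is to replace these sufficient conditions by one that is also necessary.

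Fix a nonempty open set $\Omega\subset M$; the setting of \cite{HS} is $\Omega=M$. Let $V$ be a real measurable function on $\Omega$, extended by zero. Our only standing assumption is that, for some $0<a<1$ and $b\ge0$,
\begin{equation}\label{form}
\int_M V^-|u|^2\le a\int_M|\nabla u|^2+b\int_M|u|^2,\qquad u\in H^1(M).
\end{equation}
This holds for the Kato class. When $n\ge3$ it also holds for $V^-\in L^{n/2}$ and for $V^-\le c\,d_g(x,x_0)^{-2}$ with $c<(n-2)^2/4$, where eigenfunctions can be unbounded. Taking $u=1$ shows that $V^-\in L^1$. Nothing is assumed about $V^+=\max\{0,V\}$. The form
\[
q_V(u)=\int_\Omega|\nabla u|^2+V|u|^2,\qquad u\in\Q=\Bigl\{u\in H^1_0(\Omega):\int V^+|u|^2<\infty\Bigr\},
\]
is closed and bounded below. It defines a self-adjoint operator $H_V$ with discrete spectrum in the $L^2$-closure of $\Q$. We let $N_V(\la)$ be the number of its eigenvalues below $\la^2$. (Counting $\la^2$ as well would change none of the asymptotic formulae.)

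The error term turns out to be governed by the cost of approximating the constant function:
\begin{equation}\label{E}
\E(\la)=\min_{u\in\Q}\Bigl\{\la^{-2}q_{V^+}(u)+\int_\Omega|1-u|^2\Bigr\}.
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{form}. There are constants $C$ and $\la_0$, depending only on $(M,g)$, $a$ and $b$, such that
\begin{equation}\label{bound}
\bigl|N_V(\la)-c_n|\Omega|\la^n\bigr|\le C\bigl(\la^{n-1}+\la^n\E(\la)\bigr),\qquad\la\ge\la_0.
\end{equation}
Furthermore, for each $0<\gamma\le1$ the following are equivalent:
\begin{enumerate}
\item[(i)] $N_V(\la)=c_n|\Omega|\la^n+O(\la^{n-\gamma})$ as $\la\to\infty$;
\item[(ii)] $\Tr e^{-tH_V}=(4\pi t)^{-n/2}|\Omega|+O(t^{-(n-\gamma)/2})$ as $t\to0$;
\item[(iii)] $\E(\la)=O(\la^{-\gamma})$ as $\la\to\infty$.
\end{enumerate}
\end{theorem}

The main case is $\gamma=1$. Condition (iii) does not involve $V^-$, and it can be checked with a single test function.

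\begin{corollary}\label{cor}
Assume \eqref{form}. Then $N_V(\la)=c_n|\Omega|\la^n+O(\la^{n-1})$ in each of the following cases.
\begin{enumerate}
\item[(a)] $\Omega=M$ and $V^+\in L^1(M)$.
\item[(b)] The function $\delta(x)=d_g(x,M\setminus\Omega)$ satisfies $|\{0<\delta<r\}|=O(r)$, and $V^+\le V_1+C\delta^{-2}$ for some $V_1\in L^1(\Omega)$.
\end{enumerate}
\end{corollary}

Indeed, in case (a) the choice $u=1$ gives $\E(\la)\le\la^{-2}\|V^+\|_1$. In case (b), $u=\min\{1,\la\delta\}$ gives $\E(\la)\lesssim\la^{-2}+\int_\Omega\min\{1,(\la\delta)^{-2}\}\lesssim\la^{-1}$.

Case (b) appears to be new even for $V=0$. A bounded open subset of $\mathbb R^n$ can be placed in a flat torus, so the Dirichlet Laplacian on every bounded Lipschitz domain obeys the Weyl law with error $O(\la^{n-1})$. The method of Courant \cite{Co} gives $O(\la^{n-1}\log\la)$ for such domains; see Netrusov and Safarov \cite{NS}. The sharp bound is due to Seeley \cite{Se} for smooth boundaries, and Bronstein and Ivrii \cite{BI} work with somewhat more than $C^1$ regularity. On Lipschitz domains, Frank and Larson \cite{FL} obtained sharp asymptotics for Riesz means of every positive order. In the plane, Tang and Wang \cite{TW} have recently established P\'olya's upper bound for simply connected domains, and Baur \cite{Ba} has found an exact expression for the error in rectifiable Jordan domains. Their methods are two-dimensional and are not used here. That a capacitary quantity such as $\E$, rather than the Minkowski content, should govern the error was pointed out by Brossard and Carmona \cite{BC}.

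\medskip
\noindent{\bf Remarks.} 1. Let $\Omega=M$ and $V=d_g(x,\Sigma)^{-\alpha}$, where $\Sigma$ is a closed submanifold of codimension $k$. Then $V\in L^1$ only for $\alpha<k$, while the sharp Weyl law holds exactly when $\alpha\le2k$. For sufficiency take $u=\min\{1,\la\,d_g(x,\Sigma)^k\}$ in \eqref{E}. For necessity, minimize the integrand pointwise to get $|\{V>\la^2\}|\le2\E(\la)$.

2. One cannot allow $a=1$ in \eqref{form}. Let $n\ge4$, and take disjoint balls $B_k$ and smooth $\mu_k\ge0$ of mass $2^{-k}$ supported near their centers. Put $\psi=1+\sum(1-\Delta_g)^{-1}\mu_k$ and $V=-\sum\mu_k/\psi$. Since $(1-\Delta_g+V)\psi=1$, we have \eqref{form} with $a=b=1$, and $q_V(\eta_k\psi)\le\int\psi^2|\nabla\eta_k|^2$ for $\eta_k\in C_0^\infty(B_k)$. Fix $\eta_k$ equal to one near the center. As the support of $\mu_k$ shrinks, this integral stays bounded, while $\|\eta_k\psi\|_2\to\infty$ because the Green function is not in $L^2$. So we can arrange that $q_V(u)\le\|u\|_2^2$ on a space of infinite dimension.
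\medskip

We turn to improvements of \eqref{weyl}. These are inherited by $H_V$ through the following comparison.

\begin{theorem}\label{transfer}
Assume \eqref{form} and $|M\setminus\Omega|=0$. For $\la\ge\la_0$ and $0<\e\le1$,
\[
N^0(\la-\e)-C\e^{-1}\la^n\E(\la)\le N_V(\la)\le N^0(\la+\e)+C\e^{-1}\la^{n-2}.
\]
\end{theorem}

For $\Omega=M$ and $V\in L^1$ the loss is $\e^{-1}\la^{n-2}$, compared with $\e^{-1}\la^{n-3/2}$ in \cite{HS}. Thus any error bound $O(\la^\theta)$ with $\theta\ge n-\frac32$ passes from $N^0$ to $N_V$.

Recall that the error in \eqref{weyl} is $o(\la^{n-1})$ if the periodic geodesics form a null set in $S^*M$, by Duistermaat and Guillemin \cite{DG}. It is $O(\la^{n-1}/\log\la)$ if the sectional curvatures are nonpositive, by B\'erard \cite{Be}.

\begin{theorem}\label{DG}
Assume \eqref{form} and $|M\setminus\Omega|=0$. If the periodic geodesics form a null set, then
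\[
N_V(\la)=c_n|M|\la^n+o(\la^{n-1})\quad\text{if and only if}\quad\E(\la)=o(\la^{-1}).
\]
If the sectional curvatures are nonpositive and $\E(\la)=O(\la^{-1}(\log\la)^{-2})$, then the error is $O(\la^{n-1}/\log\la)$.
\end{theorem}

On tori the exponent $n-\frac32$ can be lowered to $n-2$.

\begin{theorem}\label{torus}
Let $\Omega=M$ be a flat torus with $N^0(\la)=c_n|M|\la^n+O(\la^\theta)$, where $n-2\le\theta\le n-1$. If $V\in L^1(M)$ satisfies \eqref{form}, then
\[
N_V(\la)=c_n|M|\la^n+O(\la^\theta+\la^{n-2}\log\la).
\]
If also $|V|\log(2+|V|)\in L^1(M)$, the error is $O(\la^\theta)$.
\end{theorem}

In particular Hlawka's bound \cite{Hl}, with $\theta=n-2+\frac2{n+1}$, holds for all such $V\in L^1$. In \cite{HS} this required $V\in L^p$ with $p>\frac{2n}{n+2}$ when $n\ge3$. On $\mathbb R^n/\mathbb Z^n$ with $n\ge5$ one can take $\theta=n-2$, and this is optimal already for $V=0$ (see \cite{Wa}). We obtain this error for $V\in L\log L$, where \cite{HS} has $O(\la^{n-2+\e})$ for $V\in L^2$. We do not know whether the logarithm in Theorem~\ref{torus} is needed for $V\in L^1$. Nor do we know the optimal power of the logarithm in the last hypothesis of Theorem~\ref{DG}.

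The proof does not use the wave equation for $H_V$. We first trap $N_V(\la)$ between the counting functions of two bounded, $\la$-dependent potentials. We recover these from a regularized determinant with complex, absorbing potentials, in the spirit of Krein's formula for the spectral shift and of Pleijel's contour argument \cite{Pl}. The derivative of this determinant is the diagonal of a damped resolvent. We bound it with a Morawetz multiplier, as in Perthame and Vega \cite{PV}; the point is that the damping controls the errors which it creates. Finally, a radiation estimate of the type in Ikebe and Sait\=o \cite{IS} shows that weak, slowly varying damping reflects very little. This is what removes Courant's logarithm.

\section{Preliminaries and reduction to bounded potentials}

We write $X\lesssim Y$ for $X\le CY$. Until Section~\ref{sectorus}, constants depend only on $(M,g)$, $a$, $b$ and an upper bound for the sup-norms of the bounded potentials involved.

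Let $\la$ be large and $h=1/\la$. Unless we say otherwise, \emph{we replace $g$ by $\la^2g$}. Thus $\Delta$, $\nabla$, the distance $d$, the balls $B(x,r)$, integrals and $L^p$-norms refer to the new metric, while $|E|$ and $\E(\la)$ keep their meaning. The energy $\la^2$ becomes $1$, and $V^\pm$ becomes $V_\pm=h^2V^\pm$. Set
\[
D=-\Delta-1,
\]
and let $z_j\ge-1$ be its eigenvalues, with real orthonormal eigenfunctions $e_j$. For a bounded real function $W$, let $\nu(W)$ be the number of negative eigenvalues of $D+W$.

We use the following standard facts, all uniform in $\la$. The pointwise Weyl law \cite{Ho} reads
\begin{equation}\label{ptwise}
\sum_{z_j<z}e_j(x)^2=c_n(1+z)^{n/2}+O\bigl(h(2+z)^{n/2}\bigr),\qquad z\ge-1.
\end{equation}
Balls of radius $r$ have volume $\lesssim r^n$. The kernel of $e^{t\Delta}$ satisfies \cite{LY}
\begin{equation}\label{gauss}
p_t(x,x')\lesssim t^{-n/2}e^{-cd(x,x')^2/t},\qquad0<t\le2.
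\end{equation}
Finally, fix $L=r_0\la$ with $r_0$ small. Then $10L$ is less than the injectivity radius. Balls of radius $\ell\le10L$ have volume $\approx\ell^n$ and satisfy the $L^1$ Poincar\'e inequality with constant $O(\ell)$. For $r=d(x,\cdot\,)\le10L$,
\begin{equation}\label{hess}
\nabla^2r\ge\frac3{4r}\ \text{ on }(\nabla r)^\perp,\qquad|\nabla^2r|\lesssim\frac1r,\qquad|\nabla(r\Delta r)|\lesssim h.
\end{equation}

The next two propositions, proved in Section~\ref{secproof}, are our main estimates. In both, $W$ is bounded and real, and no regularity is required of it.

\begin{proposition}\label{stable}
For $0<\e\le1$,
\[
N^0(\la-\e)-C\e^{-1}\|W\|_1\le\nu(W)\le N^0(\la+\e)+C\e^{-1}\|W\|_1.
\]
\end{proposition}

\begin{proposition}\label{step}
Let $\beta\in W^{1,1}(M)$ with $0\le\beta\le1$, and put
\[
m=\la^{n-1}+\int\bigl(|\nabla\beta|+\beta(1-\beta)+|W-3\beta|\bigr).
\]
Then $\nu(W)=c_n\int(1-\beta)+O(m)$.
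\end{proposition}

To apply them, let $w$ be the minimizer in \eqref{E}. Truncation shows that $0\le w\le\one_\Omega$. The Euler--Lagrange equation is
\begin{equation}\label{EL}
\int\nabla w\cdot\nabla v+V_+wv=\int(1-w)v,\qquad v\in\Q.
\end{equation}
Taking $v=w$ gives
\begin{equation}\label{energy}
\la^n\E(\la)=\int_\Omega|\nabla w|^2+V_+w^2+(1-w)^2=\int_\Omega(1-w).
\end{equation}

\begin{lemma}\label{reduce}
There are constants $\tau,C>0$ such that $\nu(W_1)\le N_V(\la)\le\nu(W_2)$, where
\[
W_1=3(1-w),\qquad W_2=3\cdot\one_{M\setminus\Omega}-Ce^{\tau\Delta}V_-.
\]
Moreover, $\|e^{\tau\Delta}V_-\|_\infty\lesssim1$ and $\|e^{\tau\Delta}V_-\|_1\lesssim\la^{n-2}$.
\end{lemma}

\begin{proof}
By the min-max principle, $N_V(\la)$ is the largest dimension of a subspace of $\Q$ on which
\[
q(u)=\int|\nabla u|^2+(V_+-V_--1)|u|^2
\]
is negative definite. For real $u\in C^\infty(M)$, use \eqref{EL} with $v=wu^2$ to get
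\[
q(wu)\le\int w^2|\nabla u|^2+(w-2w^2)u^2\le\int|\nabla u|^2+(W_1-1)u^2.
\]
Here we used $1+w-2w^2=(1-w)(1+2w)\le W_1$. This proves the lower bound.

For the upper bound let $A=D+3\cdot\one_{M\setminus\Omega}\ge-1$, and fix $a<a'<1$. Given $u\in\Q$, put $v=e^{-\tau A}u$, $u_1=e^{-\tau A}v$ and $u_2=u-u_1$. Since $|u|^2\le(a'/a)|u_2|^2+C|u_1|^2$, assumption \eqref{form} gives, once $bh^2\le a$,
\[
q(u)\ge\langle Au,u\rangle-a'\langle(A+2)u_2,u_2\rangle-C\int V_-|u_1|^2.
\]
If $\tau$ is small, then for all $z\ge-1$,
\[
\frac z{1-e^{-2\tau z}}\ge\max\Bigl\{z,\frac{e^{-2\tau}}{2\tau}\Bigr\}\ge a'(z+2),
\]
and therefore $z-a'(z+2)(1-e^{-2\tau z})^2\ge ze^{-2\tau z}$. By the spectral theorem the first two terms in the lower bound for $q(u)$ add up to at least $\langle Av,v\rangle$. Also $|u_1|\le e^\tau e^{\tau\Delta}|v|$, so $|u_1|^2\lesssim e^{\tau\Delta}(|v|^2)$. Hence $q(u)\ge\langle(D+W_2)v,v\rangle$, which gives $N_V(\la)\le\nu(W_2)$.

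Testing \eqref{form} with bump functions gives $\int_{B(x,1)}V_-\lesssim1$, and testing it with $1$ gives $\|V_-\|_1\lesssim\la^{n-2}$. The last assertions follow from this and \eqref{gauss}.
\end{proof}

Theorem~\ref{transfer} is immediate from Lemma~\ref{reduce}, \eqref{energy} and Proposition~\ref{stable}. To deduce \eqref{bound}, take $\beta=(1-w)^2$. Off $\Omega$ we have $\beta=1$, and $\nabla\beta=0$ almost everywhere. On $\Omega$ we have $|\nabla\beta|\le(1-w)^2+|\nabla w|^2$ and $\beta\le1-w$. So, for both $W=W_1$ and $W=W_2$, \eqref{energy} gives
\[
m\lesssim\la^{n-1}+\la^n\E(\la),\qquad\int(1-\beta)=\la^n|\Omega|+O(\la^n\E(\la)).
\]
Proposition~\ref{step} now yields \eqref{bound}.

\medskip

We next express $\nu(W)$ through complex potentials. Let $U\in L^\infty(M)$ with $\operatorname{ess\,sup}\im U<0$, and write $A_U=D+U$. The resolvents $(A_U+t)^{-1}$, $t\in\mathbb R$, are uniformly bounded. By the Dyson series, the kernel of $e^{-tA_U}$ is symmetric, and for $t\le2$ it is dominated by $Cp_t$. Define
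\[
\Lambda(z)=-\int_0^\infty\frac{e^{-2(z+t)}}{z+t}\,dt,\qquad F(U)=-\int_0^\infty\Tr\bigl(e^{-2(A_U+t)}(A_U+t)^{-1}\bigr)\,dt.
\]
Thus $F(U)=\Tr\Lambda(A_U)$. Since $\Lambda'(z)=e^{-2z}/z$, the function $\Lambda(z)-\log z$ is entire and is real on $\mathbb R$. So $F$ is a regularized $\log\det A_U$.

The function $F$ is holomorphic in $U$. Duhamel's formula, the resolvent identity and the cyclicity of the trace show that its derivative in the direction $\dot U$ is
\begin{equation}\label{deriv}
\Tr\bigl(\dot Ue^{-A_U}A_U^{-1}e^{-A_U}\bigr)=\int\dot U(x)\,\Gamma_U(x)\,dx,
\end{equation}
where
\begin{equation}\label{Gamma}
\Gamma_U(x)=\int fu,\qquad f=e^{-A_U}(\,\cdot\,,x),\qquad u=A_U^{-1}f.
\end{equation}

Let $P(\xi)=\frac{15}{16}(1-\xi^2)^2$, a probability density on $[-1,1]$. Let $\mathcal C$ be the upper unit semicircle, oriented from $-1$ to $1$. On $\mathcal C$ we have $|P(\xi)|\lesssim(\im\xi)^2$.

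\begin{lemma}\label{taub}
Let $W$ and $y$ be bounded and real with $\inf y>0$, and put
\[
\nu_\pm(W,y)=-\frac1\pi\im\int_{\mathcal C}F\bigl(W+(\pm1-\xi)y\bigr)P(\xi)\,d\xi.
\]
Then $\nu(W+2y)\le\nu_+(W,y)\le\nu(W)\le\nu_-(W,y)\le\nu(W-2y)$.
\end{lemma}

\begin{proof}
Subtract $i\delta$ from the potential, with $\delta>0$, and deform $\mathcal C$ to $[-1,1]$. Now let $\delta\to0$. On $\mathcal C$ we may pass to the limit because, for fixed $\la$, $W$ and $y$, we have $F=O(1/\im\xi)$. On $[-1,1]$, the quantity $-\pi^{-1}\im F$ converges boundedly to $\nu(W+(\pm1-\xi)y)$, except at the finitely many $\xi$ for which zero is an eigenvalue. Hence
\[
\nu_\pm(W,y)=\int_{-1}^1\nu\bigl(W+(\pm1-\xi)y\bigr)P(\xi)\,d\xi,
\]
and the lemma follows because $\nu$ is nonincreasing.
\end{proof}

\section{Proof of the universal bounds}\label{secproof}

\subsection*{A diagonal bound for damped resolvents}

Put $U^\sharp(x)=\int_{B(x,1)}|U|$. For $\kappa\ge1$, let $\A_\kappa$ be the set of potentials $U$, bounded by a fixed constant, such that
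\[
h+U^\sharp\le-\kappa\im U.
\]
This set is convex. Fix $x\in M$, let $f$ and $u$ be as in \eqref{Gamma}, and write
\[
r=d(x,\cdot\,),\qquad[u]^2=|u|^2+|\nabla u|^2,\qquad\sigma_R=\frac R{(R+r)^2}.
\]
By \eqref{gauss}, $|f|\lesssim e^{-3r}$. Interior elliptic estimates for $Du=f-Uu$ then give
\begin{equation}\label{interior}
[u](x')^2\lesssim\int_{B(x',1)}|u|^2+e^{-6r(x')},\qquad x'\in M.
\end{equation}

\begin{lemma}\label{diag}
If $U\in\A_\kappa$ and $1\le R\le\la$, then
\[
\int e^{-r}[u]\lesssim\kappa,\qquad\int(h+|U|+\sigma_R)[u]^2\lesssim\kappa^2.
\]
In particular $|\Gamma_U(x)|\lesssim\kappa$, and
\begin{equation}\label{lip}
|F(U)-F(U')|\lesssim\kappa\|U-U'\|_1,\qquad U,U'\in\A_\kappa.
\end{equation}
\end{lemma}

\begin{proof}
Let $I=\int e^{-r}[u]$ and $y=-\im U$. We have $\int y|u|^2=-\im\int f\bar u\lesssim I$. So by \eqref{interior},
\begin{equation}\label{damp}
\int(h+|U|)[u]^2\lesssim\int(h+U^\sharp)|u|^2+1\lesssim\kappa I+1.
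\end{equation}

For a real Lipschitz function $\psi$ and a real Lipschitz vector field $Z$, integration by parts gives
\begin{align}
\int\psi\bar u\,Du&=\int\psi(|\nabla u|^2-|u|^2)+\int\bar u\,\nabla\psi\cdot\nabla u,\label{id1}\\
\re\int(Z\bar u)\,Du&=\re\int\nabla Z(\nabla u,\nabla\bar u)-\frac12\int(\operatorname{div}Z)(|\nabla u|^2-|u|^2).\notag
\end{align}
Let $\varphi(r)=\vartheta(r/L)\,r/(R+r)$, where $0\le\vartheta\le1$ is smooth, equals $1$ on $[0,6]$ and vanishes on $[7,\infty)$. Take $Z=\varphi\nabla r$ and $\psi=\frac12\varphi\Delta r$, so that $\operatorname{div}Z=\varphi'+2\psi$. By \eqref{hess}, $|\psi|\lesssim(R+r)^{-1}$ and $|\nabla\psi|\lesssim(R+r)^{-2}$. Adding the real parts of the two identities, we obtain
\begin{equation}\label{mor}
\re\int(\varphi\,\partial_r\bar u+\psi\bar u)\,Du=\int\frac{\varphi'}2\bigl(|\partial_ru|^2+|u|^2\bigr)+\int\mathcal T,
\end{equation}
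where, with $\nabla^\perp u$ denoting the angular gradient,
\[
\mathcal T=\varphi\,\nabla^2r(\nabla u,\nabla\bar u)-\frac{\varphi'}2|\nabla^\perp u|^2+\re\bigl(\bar u\,\nabla\psi\cdot\nabla u\bigr).
\]
For $r\le6L$ we have $\varphi/r\ge\varphi'=\sigma_R$. Thus \eqref{hess} gives
\begin{equation}\label{T}
\begin{aligned}
&\mathcal T\ge\tfrac14\sigma_R|\nabla^\perp u|^2-CR^{-1}\sigma_R[u]^2&&\text{if }r\le6L,\\
&\varphi'=O(h),\qquad\mathcal T=O(h[u]^2)&&\text{if }6L\le r\le7L.
\end{aligned}
\end{equation}
Note also that $\sigma_R\lesssim h$ for $r\ge6L$. If $R_0$ is a large enough constant and $R_0\le R\le\la$, we conclude from \eqref{mor}, \eqref{T} and \eqref{damp} that
\[
\int\sigma_R[u]^2\lesssim\int|Du|\,[u]+h\int[u]^2\lesssim\kappa I+1.
\]
The same bound follows for $1\le R\le R_0$, since then $\sigma_R\approx\sigma_{R_0}$. By the Cauchy--Schwarz inequality, $I^2\lesssim\int\sigma_1[u]^2\lesssim\kappa I+1$. So $I\lesssim\kappa$, and the stated bounds follow. For \eqref{lip}, integrate \eqref{deriv} along the segment from $U$ to $U'$.
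\end{proof}

To construct damping adapted to a rough function $W$, we use
\[
W^*(x)=\int e^{-d(x,x')}|W(x')|\,dx'.
\]
Clearly $W^\sharp+(W^*)^\sharp\lesssim W^*$, and $\|W^*\|_p\lesssim\|W\|_p$ for $p=1,\infty$.

\begin{proof}[Proof of Proposition~\ref{stable}]
Let $\delta=\e h/2$ and $y=\delta+W^*$. For $\xi\in\mathcal C$, the potentials $W+(\pm1-\xi)y$ and $(\pm1-\xi)\delta$ both lie in $\A_\kappa$ with $\kappa=C/(\e\im\xi)$. Their difference has $L^1$-norm $O(\|W\|_1)$. By \eqref{lip},
\[
|\nu_\pm(W,y)-\nu_\pm(0,\delta)|\lesssim\e^{-1}\|W\|_1.
\]
Now apply Lemma~\ref{taub}, noting that $\nu(2\delta)\ge N^0(\la-\e)$ and $\nu(-2\delta)\le N^0(\la+\e)$.
\end{proof}

\subsection*{Comparison with constant potentials}

Let $\zeta$ be a constant, and let $f_0$, $u_0$ be the functions in \eqref{Gamma} for the potential $\zeta$. Suppose that $U,\zeta\in\A_\kappa$ and that $U=\zeta$ on $B(x,t)$. By Duhamel's formula,
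\[
|f-f_0|(x')\lesssim\int_0^1\!\!\int_{r(x'')\ge t}p_{1-\tau}(x',x'')p_\tau(x'',x)\,dx''d\tau\lesssim e^{-t-r(x')}.
\]
For the last step, use $e^{t+r(x')}\le e^{d(x',x'')}e^{2r(x'')}$. By \eqref{gauss}, one of the two weighted kernels is bounded and the other is integrable. Since
\[
fu-f_0u_0=(f-f_0)(u+u_0)+f_0u-fu_0,
\]
Lemma~\ref{diag} gives
\begin{equation}\label{diff}
\Gamma_U(x)-\Gamma_\zeta(x)=\int(f_0u-fu_0)+O(\kappa e^{-t}).
\end{equation}
We estimate the integral in two ways. The first is an Agmon-type bound.

\begin{lemma}\label{local}
Suppose that $U,\zeta\in\A_\kappa$ and $U=\zeta$ on $B(x,t)$. Suppose also that, for some $h\le s\le1$, we have $|U-\zeta|\lesssim s$ on $M$ and $\operatorname{dist}(1-\zeta,[0,\infty))\ge s/4$. Then
\[
|\Gamma_U(x)-\Gamma_\zeta(x)|\lesssim\kappa^2e^{-cst}.
\]
\end{lemma}

\begin{proof}
Let $\psi=e^{4csr}$ with $c$ small. By \eqref{id1},
\[
\int\psi\bigl(|\nabla u_0|^2+(\zeta-1)|u_0|^2\bigr)=\int\psi f_0\bar u_0-\int\bar u_0\nabla\psi\cdot\nabla u_0.
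\]
The left side has modulus at least $\frac s4\int\psi|u_0|^2$. By Lemma~\ref{diag} and \eqref{interior}, the right side has modulus at most $C\kappa+Ccs\int\psi|u_0|^2$. Hence $s\int\psi|u_0|^2\lesssim\kappa$. Since $\sigma_{1/s}=s(1+sr)^{-2}$, Lemma~\ref{diag} also gives $s\int_{r\ge t}\psi^{-1}|u|^2\lesssim\kappa^2e^{-2cst}$. The integral in \eqref{diff} equals $\int(\zeta-U)uu_0$, and the lemma follows by the Cauchy--Schwarz inequality.
\end{proof}

This gives no gain when $t\le1/s$. In that range we use the fact that $u$ and $u_0$ are both nearly outgoing.

\begin{lemma}\label{rad}
Let $1\le\ell\le L$ and $U=-iy$, where $h\le y\le1$ and $|\nabla y|\le y/\ell$. Suppose that $y$ equals the constant $s$ on $B(x,\ell)$ and on $\{6L\le r\le7L\}$. Then
\[
|\Gamma_U(x)-\Gamma_{-is}(x)|\lesssim(\ell^{-1}+h/s)^{1/2}.
\]
\end{lemma}

\begin{proof}
Both potentials lie in $\A_\kappa$ with $\kappa\approx1$. We use \eqref{mor} with $R=\ell$ and subtract from it the identity
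\[
\im\int\varphi\bar u\,Du=\int\varphi'\im(\bar u\,\partial_ru),
\]
which follows from \eqref{id1}. Since $|\partial_ru-iu|^2=|\partial_ru|^2+|u|^2-2\im(\bar u\partial_ru)$, we get
\begin{equation}\label{radid}
\int\frac{\varphi'}2|\partial_ru-iu|^2+\int\mathcal T=\re\int(\varphi\,\partial_r\bar u+\psi\bar u+i\varphi\bar u)\,Du.
\end{equation}
By Lemma~\ref{diag},
\[
\int\sigma_\ell[u]^2\lesssim1,\qquad h\int_{6L\le r\le7L}[u]^2\le\frac hs\int y[u]^2\lesssim\frac hs.
\]
So by \eqref{T}, the left side of \eqref{radid} is at least
\[
\frac1{8\ell}\int_{r\le\ell}|\partial_ru-iu|^2-C(\ell^{-1}+h/s).
\]

On the right side, $Du=f+iyu$. The contribution of $f$ is $O(\ell^{-1})$, because $\varphi+|\psi|\lesssim(1+r)/\ell$. The contribution of $iyu$ is
\begin{align*}
\int y\varphi\bigl(\im(\bar u\,\partial_ru)-|u|^2\bigr)&\le\frac12\int y\varphi\bigl(|\nabla u|^2-|u|^2\bigr)\\
&=\frac12\re\int y\varphi\bar uf-\frac12\re\int\bar u\,\nabla(y\varphi)\cdot\nabla u,
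\end{align*}
where we used \eqref{id1} again. As $|\nabla(y\varphi)|\lesssim y/\ell$, this is also at most $C\ell^{-1}$. Therefore
\begin{equation}\label{out}
\frac1\ell\int_{r\le\ell}|\partial_ru-iu|^2\lesssim\ell^{-1}+h/s.
\end{equation}
The same argument gives \eqref{out} for $u_0$.

Let $\eta(r)$ equal $1$ for $r\le\ell/2$ and $0$ for $r\ge\ell$, with $|\eta'|\lesssim1/\ell$. Inserting $\eta$ into the integral in \eqref{diff} changes it by $O(e^{-\ell})$. Since the two potentials agree on $B(x,\ell)$, Green's formula gives
\[
\int\eta\,(f_0u-fu_0)=\int\eta'\,\bigl(u\,(\partial_ru_0-iu_0)-u_0\,(\partial_ru-iu)\bigr).
\]
Now use \eqref{out} and the bound $\ell^{-1}\int_{r\le\ell}(|u|^2+|u_0|^2)\lesssim1$ from Lemma~\ref{diag}.
\end{proof}

\subsection*{Handling step potentials}

We now prove Proposition~\ref{step}. Until Step 5 we assume that $\beta=1$ outside a ball $B(x_0,L)$.

\smallskip
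\emph{Step 1: regularization of $\beta$.} For $1\le\ell\le L$, let $\beta_\ell(x)$ be the mean of $\beta$ over $B(x,\ell)$. Set
\[
S_\ell=\{\beta_\ell\ge\tfrac12\},\qquad t_\ell(x)=d(x,\partial S_\ell),\qquad\chi_\ell(x)=e^{-d(x,S_\ell)/\ell},
\]
with $t_\ell=\infty$ if $\partial S_\ell$ is empty. Note that $S_\ell$ contains the complement of $B(x_0,2L)$. We claim that
\begin{gather}
\int e^{-t_\ell/T}\lesssim m\,\ell^{1-n}T^n\quad\text{for }T\gtrsim\ell,\label{layer}\\
\|\chi_\ell-\one_{S_\ell}\|_1+\|\one_{S_\ell}-\beta\|_1\lesssim\ell m.\label{close}
\end{gather}

If $x\in\partial S_\ell$, then $\beta_\ell(x)=\frac12$. Integrate $\frac14\le\frac12|\beta-\frac12|+\beta(1-\beta)$ over $B(x,\ell)$ and use Poincar\'e's inequality to get
\[
\ell^{n-1}\lesssim\int_{B(x,\ell)}|\nabla\beta|+\beta(1-\beta).
\]
A maximal $2\ell$-separated subset of $\partial S_\ell$ therefore has $O(m\ell^{1-n})$ points. This gives \eqref{layer}, and hence the bound for the first term in \eqref{close}. For the second term, use
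\[
|\one_{S_\ell}-\beta|\le2|\beta_\ell-\beta|+2\beta(1-\beta)
\]
together with $\|\beta_\ell-\beta\|_1\lesssim\ell\|\nabla\beta\|_1$, which also follows from Poincar\'e's inequality.

\smallskip
\emph{Step 2: turning on the damping.} For $\im\zeta<0$, put
\[
U_{\zeta,\ell}=\zeta\chi_\ell-ih(1-\chi_\ell),\qquad\Phi(x,\zeta)=\sum_j\Lambda(z_j+\zeta)e_j(x)^2,
\]
so that $\partial_\zeta\Phi(x,\zeta)=\Gamma_\zeta(x)$. We shall estimate
\[
\mathcal R(\zeta,\ell)=F(U_{\zeta,\ell})-\int\beta(x)\Phi(x,\zeta)\,dx-\int(1-\beta(x))\Phi(x,-ih)\,dx.
\]
Clearly $\mathcal R(-ih,\ell)=0$. If $U=U_{\zeta,\ell}$ and $\zeta$ lie in $\A_\kappa$, then \eqref{deriv}, \eqref{close} and Lemma~\ref{diag} give
\begin{equation}\label{dR}
|\partial_\zeta\mathcal R|=\Bigl|\int\chi_\ell\Gamma_U-\beta\,\Gamma_\zeta\Bigr|\lesssim\kappa\ell m+\int_{S_\ell}|\Gamma_U-\Gamma_\zeta|.
\end{equation}

First let $\zeta=-is$ with $h\le s\le1$. Then $U=-iy$, where $y=h+(s-h)\chi_\ell$. Thus $|\nabla y|\le y/\ell$ and $\kappa\approx1$. Put
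\[
\rho=s+h/s,\qquad\alpha=1/(8n),
\]
and choose $\ell\in[1,L]$ with $\ell\approx\rho^\alpha/s$. This is possible because $1\le\rho^\alpha/s\le2\la$.

The points of $S_\ell$ with $t_\ell\le\ell$ contribute $O(\ell m)$ to \eqref{dR}, by \eqref{layer}. At the other points of $S_\ell$ we claim that
\[
|\Gamma_U-\Gamma_\zeta|\lesssim\min\{\rho^{1/4},e^{-cst_\ell}\}\le\rho^{1/8}e^{-cst_\ell/2}.
\]
The exponential bound is Lemma~\ref{local}. For $x\in B(x_0,3L)$, the other bound follows from Lemma~\ref{rad}, since $\ell^{-1}+h/s\lesssim\rho^{1-\alpha}$. For the remaining $x$ we have $t_\ell\ge L$, and so $e^{-cst_\ell}\lesssim h/s\lesssim\rho^{1/4}$. Using \eqref{layer} with $T\approx1/s$, we conclude that
\[
|\partial_\zeta\mathcal R(-is,\ell)|\lesssim\ell m+\rho^{1/8}m\,\ell^{1-n}s^{-n}\approx\rho^\alpha m/s.
\]

Divide $[h,1]$ into dyadic intervals. Keep $\ell$ fixed on each, with $\ell=1$ on the last one. By \eqref{lip} and \eqref{close}, changing $\ell$ at a dividing point changes $\mathcal R$ by $O(s\ell m)=O(\rho^\alpha m)$. The sum of $\rho^\alpha$ over dyadic $s\in[h,1]$ is bounded independently of $h$. Hence
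\[
|\mathcal R(-i,1)|\lesssim m.
\]

\emph{Step 3: moving to the elliptic region.} Let $2\le\re\zeta_*\le4$ and $\im\zeta_*=-\delta$, with $0<\delta\le\frac12$. Let $\zeta$ run along the segment from $-i$ to $\zeta_*$. Then $\operatorname{dist}(1-\zeta,[0,\infty))\ge\frac14$. Also
\[
U_{\zeta,1}^\sharp\lesssim h+\chi_1,\qquad-\im U_{\zeta,1}\ge\tfrac\delta2(h+\chi_1),
\]
so \eqref{dR} applies with $\kappa\approx1/\delta$. Lemma~\ref{local} with $s=1$ and \eqref{layer} give $|\partial_\zeta\mathcal R(\zeta,1)|\lesssim\delta^{-2}m$. Consequently,
\begin{equation}\label{Rstar}
|\mathcal R(\zeta_*,1)|\lesssim\delta^{-2}m.
\end{equation}

\emph{Step 4: counting.} Put $y=h+\frac12\chi_1+(W-3\chi_1)^*$. For $\xi\in\mathcal C$, let
\[
U=W+(\pm1-\xi)y,\qquad\zeta_*=3+\tfrac12(\pm1-\xi).
\]
Both $U$ and $U_{\zeta_*,1}$ lie in $\A_\kappa$ with $\kappa=C/\im\xi$. Moreover $\|U-U_{\zeta_*,1}\|_1\lesssim m$, by \eqref{close} and because $h\int1\lesssim\la^{n-1}$. So \eqref{lip} and \eqref{Rstar} give
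\[
F(U)=\int\beta\,\Phi(x,\zeta_*)\,dx+\int(1-\beta)\Phi(x,-ih)\,dx+O\bigl(m(\im\xi)^{-2}\bigr).
\]
We integrate this against $P(\xi)\,d\xi$ over $\mathcal C$. The function $\Phi(x,\zeta)$ is holomorphic for $\re\zeta>1$ and real for real $\zeta>1$. The first term therefore has a real integral, and
\begin{equation}\label{nupm}
\nu_\pm(W,y)=-\frac1\pi\int(1-\beta)\im\Phi(x,-ih)\,dx+O(m).
\end{equation}

If $E(x,z)$ denotes the left side of \eqref{ptwise}, integration by parts gives
\[
-\frac1\pi\im\Phi(x,-ih)=\frac1\pi\int_{-1}^\infty e^{-2z}\,\frac{h\cos2h+z\sin2h}{z^2+h^2}\,E(x,z)\,dz=c_n+O(h).
\]
For the last equality, note that the error in \eqref{ptwise} contributes $O(h)$. In the main term, expand $e^{-2z}(1+z)^{n/2}$ to first order at $z=0$; odd functions integrate to zero over $[-1,1]$. By \eqref{nupm} and Lemma~\ref{taub}, $\nu(W)=c_n\int(1-\beta)+O(m)$.

\smallskip
\emph{Step 5: general $\beta$.} Cover $M$ by balls $B_1,\dots,B_k$ of radius $L/2$, with $k$ independent of $\la$. Let $Q_j=B_j\setminus\bigcup_{i<j}B_i$. Let $\Sigma$ be the $2$-neighborhood of $\bigcup_j\partial B_j$, which has volume $O(\la^{n-1})$. Using products of cutoffs in the distances to the centers, choose smooth functions $0\le\eta_j\le1$, with uniformly bounded first and second derivatives, such that $\eta_j=\one_{Q_j}$ off $\Sigma$. We can do this so that either the $\eta_j$ have disjoint supports, or $\sum\eta_j^2=1$.

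In the first case set $W_j=\eta_j^2W+3(1-\eta_j^2)-\eta_j\Delta\eta_j$. The identity
\[
\int|\nabla(\eta_ju)|^2=\int\eta_j^2|\nabla u|^2-\eta_j(\Delta\eta_j)|u|^2
\]
shows that $\langle(D+W)\eta_ju,\eta_ju\rangle\le\langle(D+W_j)u,u\rangle$. Hence $\nu(W)\ge\sum\nu(W_j)$.

In the second case set $W_j=W-\sum_i|\nabla\eta_i|^2$ where $\eta_j\ne0$, and $W_j=3$ elsewhere. The IMS localization formula
\[
\langle(D+W)u,u\rangle=\sum_j\langle(D+W_j)\eta_ju,\eta_ju\rangle
\]
shows that $\nu(W)\le\sum\nu(W_j)$.

In both cases, Steps 1--4 apply to $W_j$ and $\beta_j=1-\eta_j^2(1-\beta)$, with error $O(m)$. Since $\sum_j\int(1-\beta_j)=\int(1-\beta)+O(\la^{n-1})$, Proposition~\ref{step} follows.\qed

\subsection*{Necessity of the condition}

We have now proved \eqref{bound} and Theorem~\ref{transfer}. In this subsection we return to the original metric $g$, and $p_t$ denotes its heat kernel.

\begin{proposition}\label{heat}
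There is a constant $c>0$ such that, as $t\to0$,
\[
\Tr e^{-2tH_V}\le(8\pi t)^{-n/2}|\Omega|-c\,t^{-n/2}\E(t^{-1/2})+O(t^{3/4-n/2}).
\]
\end{proposition}

\begin{proof}
Suppose first that $V\ge0$. Extend $e^{-tH_V}$ by zero to $L^2(M)$, and let $k_t$ be its kernel. By the monotone convergence theorem for forms \cite{Si}, this operator is the strong limit of the Dirichlet semigroups with potentials $\min\{V,j\}$. Hence $0\le k_t\le p_t$, and $k_t$ vanishes off $\Omega\times\Omega$. Put $\rho_t=p_t-k_t$ and
\[
Q(t)=\int_\Omega\!\int_M\rho_t(x,x')\,dx'dx,\qquad J(t)=\int_\Omega\!\int_M\rho_t(x,x')\,d_g(x,x')^4\,dx'dx.
\]
Then $Q(t)=\langle(1-e^{-tH_V})\one_\Omega,\one_\Omega\rangle$ is nondecreasing. Since $e^{-s}\le(1+s)^{-1}$ for $s\ge0$,
\[
Q(t)\ge\bigl\langle\bigl(1-(1+tH_V)^{-1}\bigr)\one_\Omega,\one_\Omega\bigr\rangle=\E(t^{-1/2}).
\]

As operators, $\rho_{2t}=\rho_tp_t+k_t\rho_t$. We also have $\int p_t(x,x')d_g(x,x')^4dx'\lesssim t^2$, and $(X+Y)^4\le\frac32X^4+CY^4$ for $X,Y\ge0$. Applying the last inequality with $X$ the length of the step governed by $\rho_t$, we get
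\[
J(2t)\le3J(t)+Ct^2Q(t).
\]
Iterate this, using the monotonicity of $Q$ and the bound $3^jJ(2^{-j}t)\lesssim(3/4)^jt^2$. The result is $J(t)\lesssim t^2Q(t)$. So at least half of $Q(t)$ comes from the region $d_g(x,x')\le C\sqrt t$. In this region $p_t\gtrsim t^{-n/2}$, by \cite{LY}. Therefore
\begin{align*}
\Tr e^{-2tH_V}=\iint k_t^2&\le\int_\Omega\!\int_M(p_t-\rho_t)\,p_t\\
&\le\int_\Omega p_{2t}(x,x)\,dx-c\,t^{-n/2}Q(t).
\end{align*}
Since $p_{2t}(x,x)=(8\pi t)^{-n/2}(1+O(t))$, this settles the case $V\ge0$.

For general $V$ we claim that
\begin{equation}\label{super}
\Tr e^{-tH_V}-\Tr e^{-tH_{V^+}}\le\Tr e^{t(\Delta_g+V^-)}-\Tr e^{t\Delta_g},
\end{equation}
where the operators on the right act on all of $M$. For bounded $V^-$, expand both differences in Dyson series in $V^-$ and compare them term by term, using $0\le k_t\le p_t$. In general, truncate $V^-$; the eigenvalues converge monotonically by the min-max principle.

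By the upper bound in Theorem~\ref{transfer}, applied to the potential $-V^-$ on $M$, the right side of \eqref{super} is
\[
\lesssim\e\,t^{(1-n)/2}+\e^{-1}t^{1-n/2}.
\]
Taking $\e=t^{1/4}$ completes the proof.
\end{proof}

\begin{proof}[End of the proof of Theorems~\ref{main} and \ref{DG}]
In Theorem~\ref{main}, (iii) implies (i) by \eqref{bound}. Next, (i) implies (ii) because
\[
\Tr e^{-tH_V}=\int_0^\infty2t\la\,e^{-t\la^2}N_V(\la)\,d\la+O(1).
\]
Finally, (ii) implies (iii) by Proposition~\ref{heat}. In the same way, an error $o(\la^{n-1})$ in (i) forces $\E(\la)=o(\la^{-1})$. The remaining assertions of Theorem~\ref{DG} follow from Theorem~\ref{transfer} and the results of \cite{DG} and \cite{Be}. In the first case take $\e$ fixed and arbitrarily small, and in the second take $\e=1/\log\la$.
\end{proof}

\section{Sharper error terms on flat tori}\label{sectorus}

We again use the metric $\la^2g$, and now take the $e_j$ to be complex exponentials, so that $|e_j|^2\approx\la^{-n}$. Let $\delta=\la^{\theta-n}\ge h^2$. The hypothesis of Theorem~\ref{torus} gives
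\begin{equation}\label{window}
\#\{j:|z_j|\le t\}\lesssim t\la^n,\qquad\delta\le t\lesssim1.
\end{equation}

\begin{proposition}\label{toruslem}
If $W$ is bounded and real, then
\[
|\nu(W)-\nu(0)|\lesssim\la^\theta+\int|W|\log(2+|W|/\delta).
\]
\end{proposition}

\begin{proof}
Let $\mathcal H$ be the closed span in $H^1(M)$ of the $e_j$ with $|z_j|>\delta$. Let $N$ be the largest dimension of a subspace of $\mathcal H$ on which
\begin{equation}\label{bad}
\langle|D|u,u\rangle\le\int|W||u|^2.
\end{equation}
On the span of the $e_j$ with $z_j>\delta$, the form of $D+W$ can be negative only where \eqref{bad} holds. On the span of those with $z_j<-\delta$, it can be nonnegative only where \eqref{bad} holds. Hence
\[
|\nu(W)-\nu(0)|\le\#\{j:|z_j|\le\delta\}+N,
\]
and the first term is $O(\la^\theta)$ by \eqref{window}.

Let $G_0=\{|W|\le\delta\}$ and $G_l=\{2^{l-1}\delta<|W|\le2^l\delta\}$ for $l\ge1$. Let $\Pi_l$ be the projection onto the $e_j$ with $\delta<|z_j|\le2^{l+4}\delta$. For $u\in\mathcal H$,
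\[
\int|W||u|^2\le2\sum_l\int_{G_l}|W||\Pi_lu|^2+2\sum_l2^l\delta\,\|u-\Pi_lu\|_2^2.
\]
Summing a geometric series shows that the last term is at most $\frac14\langle|D|u,u\rangle$. So \eqref{bad} implies
\[
\langle|D|u,u\rangle\le3\sum_l\int_{G_l}|W||\Pi_lu|^2.
\]
It follows that $N$ is at most the trace of the form on the right relative to $|D|$. By \eqref{window},
\[
N\le3\sum_l\int_{G_l}|W|\sum_{\delta<|z_j|\le2^{l+4}\delta}\frac{|e_j|^2}{|z_j|}\lesssim\sum_l(l+1)\int_{G_l}|W|,
\]
which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{torus}]
Apply Proposition~\ref{toruslem} to the potentials $W_1$ and $W_2$ of Lemma~\ref{reduce}. They are uniformly bounded and have $L^1$-norm $O(\la^{n-2})$. Since $\delta\ge h^2$, this gives the first assertion.

For the second, \eqref{EL} says that $(1-\Delta)(1-w)=V_+w$. Hence
\[
0\le W_1\le3h^2(1-\Delta)^{-1}V^+,\qquad|W_2|=Ch^2e^{\tau\Delta}V^-.
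\]
Both $(1-\Delta)^{-1}$ and $e^{\tau\Delta}$ have nonnegative symmetric kernels of total mass one. Jensen's inequality for the convex increasing function $s\log(2+s)$ therefore gives, for $i=1,2$,
\[
\int|W_i|\log(2+|W_i|/\delta)\lesssim h^2\int|V|\log(2+|V|)\lesssim\la^{n-2}.
\]
Thus $N_V(\la)=N^0(\la)+O(\la^\theta)$.
\end{proof}

\end{document}
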